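\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\tp}{\mathsf t}
\newcommand{\ii}{\mathrm i}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Rk}{Rk}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\diag}{diag}

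\begin{document}

\title[Spectra of random quantum channels]{Limiting spectral distribution of\\ random quantum channels of fixed Kraus rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every fixed $d\ge2$ and independent Haar unitary $n\times n$ matrices $U_1,\dots,U_d$, we prove that the empirical spectral distribution of $\sum_iU_i\otimes\overline{U_i}$ converges almost surely to the oriented Kesten--McKay law. We also prove convergence to a Brown measure for Haar random quantum channels of any fixed Kraus rank $d\ge2$, and for random Lindblad generators with $d\ge3$ jump operators. The main step is a polynomial lower bound on the smallest singular value. The same approach shows that adding three Haar conjugations makes an arbitrary linear map on traceless matrices quantitatively invertible, whereas two do not suffice.
\end{abstract}

\maketitle

\section{Introduction}

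The $\star$-moments of a non-normal matrix say little about its empirical spectral distribution (ESD), unless one also controls the small singular values of its shifts. Basak and Dembo \cite{BD} obtained such control for the sum of $d\ge2$ independent Haar unitary matrices. They showed that its ESD converges to the \emph{oriented Kesten--McKay law} $\mu_d$, which has the density
\begin{equation}
h_d(z)=\frac1\pi\,\frac{d^2(d-1)}{(d^2-|z|^2)^2}\,\mathbf 1_{\{|z|\le\sqrt d\}} .
\end{equation}
Their motivation was the conjecture of \cite{BCh} that $\mu_d$ also governs random $d$-regular digraphs. He and Huang \cite{HH} recently proved that conjecture for every fixed $d\ge2$.

The quantum counterpart of a random regular digraph is the channel $x\mapsto d^{-1}\sum_iU_ixU_i^*$ on the space $\M$ of complex $n\times n$ matrices. This is the random quantum expander of \cite{Has}, and its matrix is $d^{-1}\sum_iU_i\otimes\overline{U_i}$. Upper bounds on the second eigenvalue of this and related channels are well understood \cite{Has,GJN,Ti}. The bulk of the spectrum has been studied numerically and heuristically since the work of Bruzda, Cappellini, Sommers and \.Zyczkowski \cite{BCSZ}. A common heuristic replaces the tensor products by independent matrices of dimension $n^2$ with no tensor structure (see \cite{LZ,SRCP}), which here means replacing the channel by the model of \cite{BD}. Lancien, Oliveira Santos and Youssef \cite{LOY} found the limiting ESD of \emph{self-adjoint} random channels, and left the non-Hermitian problem open. To our knowledge no limit law was available for any fixed $d\ge2$. We prove one for all such $d$. The limits are Brown measures, whose definition we recall (see \cite{HL}).

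\begin{dfn}
Let $\mathfrak t$ be an element of a von Neumann algebra with a faithful normal tracial state, and let $\nu^z$ be the spectral distribution of $|\mathfrak t-z|$. The function $F(z)=\int\log s\,d\nu^z(s)$ is subharmonic and locally integrable on $\C$. The \emph{Brown measure} of $\mathfrak t$ is the probability measure $\frac1{2\pi}\Delta F$.
\end{dfn}

\begin{thm}\label{thm:KM}
Fix $d\ge2$ and let $U_1,\dots,U_d$ be independent Haar unitary $n\times n$ matrices. As $n\to\infty$, the ESD of $\sum_{i=1}^dU_i\otimes\overline{U_i}$ converges weakly, almost surely, to $\mu_d$. Moreover, once the trivial eigenvalue $d$ is removed, the spectrum converges in Hausdorff distance, in probability, to the disc $\{|z|\le\sqrt d\}$.
\end{thm}

In particular, the spectral gap of the channel tends to exactly $1-d^{-1/2}$. The proof covers two other standard models of open quantum systems. Consider the maps
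\begin{equation}\label{eq:T}
\cT_n(x)=\sum_{i=1}^dK_ixK_i^*+Gx+xG^*,\qquad x\in\M,
\end{equation}
in the following three cases, with $d$ fixed.
\begin{itemize}
\item[(U)] $d\ge2$, $G=0$, and the $K_i$ are independent Haar unitary matrices.
\item[(V)] $d\ge2$, $G=0$, and the $K_i$ are the $n\times n$ blocks of a Haar distributed isometry $\C^n\to\C^{dn}$. This is the random channel of Kraus rank $d$ from \cite{BCSZ}.
\item[(L)] $d\ge3$, the $K_i$ are complex Ginibre matrices, and $G=-\ii\alpha H-\frac12\sum_iK_i^*K_i$, where $\alpha\in\R$ is fixed and $H$ is a GUE matrix. These matrices are independent, with entries of variance $1/n$. This is a random Lindblad generator (compare \cite{DLTCZ}).
\end{itemize}
By asymptotic freeness \cite[\S5.4]{AGZ}, $(K_1,\dots,K_d,G)$ converges almost surely in $\star$-moments to a tuple $(k_1,\dots,k_d,g)$ in a tracial von Neumann algebra $(\cA,\tau)$. The $k_i$ are free Haar unitaries in case (U) and free circular elements in case (L). In case (V), $k_i=e_{1i}ue_{11}$ in the corner cut by $e_{11}$, where $u$ is a Haar unitary free from the $d\times d$ matrix units $e_{ij}$. On the tensor product of $\cA$ with its conjugate algebra, with trace $x\otimes\bar y\mapsto\tau(x)\overline{\tau(y)}$, set
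\[
\mathfrak t=\sum_{i=1}^dk_i\otimes\overline{k_i}+g\otimes1+1\otimes\bar g .
\]

\begin{thm}\label{thm:brown}
In each of the cases \textup{(U)}, \textup{(V)} and \textup{(L)}, the ESD of $\cT_n$ converges weakly, almost surely, to the Brown measure of $\mathfrak t$.
\end{thm}

Convergence to the Brown measure is now known for polynomials in Ginibre matrices \cite{Han} and in GUE matrices \cite{CKMYZ}. Those results concern tensor products with coefficients of fixed size, whereas in \eqref{eq:T} both factors grow and each determines the other. Like these works and \cite{BD,GKZ}, we use Girko's method. Let $\nu_n^z$ be the empirical law of the singular values of $\cT_n-z$. The method has three steps.

\smallskip
\noindent\textbf{Step 1}: Compare $\nu_n^z$ with $\nu^z$ down to a scale $n^{-c}$.

\smallskip
\noindent\textbf{Step 2}: Bound the smallest singular value $s_{\min}(\cT_n-z)$ from below.

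\smallskip
\noindent\textbf{Step 3}: Deduce that $\int\log s\,d\nu_n^z\to F(z)$ for almost every $z$, and take Laplacians.

\smallskip
Step 1 follows by the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}. The obstacle is Step 2. In \cite{BD} it is supplied by the theorem of Rudelson and Vershynin \cite{RV}, which needs a Haar matrix acting on the whole space. Here there are $n^2$ eigenvalues and only $O(n^2)$ random parameters, and changing one parameter perturbs $\cT_n$ by a map whose rank is of order $n$. Our main estimate is the following.

\begin{thm}\label{thm:smin}
In each of the three cases, for every $z\in\C\setminus\R$ and $a\ge1$ there is a finite $b$ such that, for all large $n$,
\[
\P\big(s_{\min}(\cT_n-z)\le n^{-b}\big)\le n^{-a}.
\]
\end{thm}

As a byproduct we obtain an analogue of the theorem of \cite{RV} for the adjoint representation. Write $\Ad_Ux=UxU^*$ and $\ad_xy=[x,y]$.

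\begin{prop}\label{prop:RV}
For every $a\ge1$ there is a finite $b$ such that the following holds for all large $n$. Let $B$ be any deterministic linear map on the traceless $n\times n$ matrices with $\|B\|\le n^a$, let $n^{-a}\le|t_i|\le n^a$, and let $U_1,U_2,U_3$ be independent Haar unitary matrices. Then, on traceless matrices,
\[
\P\Big(s_{\min}\Big(B+\sum_{i=1}^3t_i\Ad_{U_i}\Big)\le e^{-b\log^2n}\Big)\le n^{-a}.
\]
\end{prop}

The number three is optimal, since $\Ad_{U_1}-\Ad_{U_2}$ annihilates every matrix commuting with $U_2^*U_1$. We do not treat growing $d$, higher tensor powers, or case (L) with $d\le2$.

Both bounds are proved by differentiating an approximate null vector with respect to the random matrices. To describe this we need some notation. We write $\|\cdot\|_2$ for Euclidean and Hilbert--Schmidt norms, $\|\cdot\|$ for operator norms, and $s_1\ge s_2\ge\cdots$ for singular values. Maps on $\M$ are normed with respect to $\|\cdot\|_2$. We use the \emph{bilinear} pairing $\langle x,y\rangle=\Tr(xy)$, summed over components on $\M^3$. The transpose $X^\tp$ of a linear map $X$ for this pairing has the same singular values as $X$. The distance from $x\in\M$ to matrices of the form ``scalar plus rank less than $r$'' is
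\[
\sigma_r(x)=\min_{\lambda\in\C}s_r(x-\lambda I).
\]

By a \emph{polynomial} in $U=(U_1,U_2,U_3)\in\mathrm U(n)^3$ we mean a polynomial in the entries of the $U_i$ and their conjugates. For a triple $\xi$ of skew-Hermitian matrices let
\[
D_\xi X(U)=\frac d{dt}\Big|_{t=0}X(e^{t\xi_1}U_1,e^{t\xi_2}U_2,e^{t\xi_3}U_3),
\]
and extend this complex linearly to $\xi\in\M^3$. Call a matrix valued polynomial $X$ \emph{$\ell$-tame at $U$} if there are matrices $A_\xi,A'_\xi$, complex linear in $\xi\in\M^3$, such that
\begin{equation}\label{eq:tame}
D_\xi X(U)=A_\xi X(U)+X(U)A'_\xi,\qquad \|A_\xi\|,\|A'_\xi\|\le\ell\|\xi\|_2 .
\end{equation}
Near a generic point the rank of $X$ is constant, so its derivative maps its kernel into its range. The next lemma makes this quantitative, with no dependence on the coefficients of $X$.

\begin{lem}\label{lem:tame}
Let $X$ have at most $p$ rows and $p$ columns, with entries that are polynomials of degree at most $q$. If $U$ is Haar distributed, then $X$ is $\ell$-tame at $U$ with probability at least $1-Cn^3p^3q\,\ell^{-1/2}$, where $C$ is an absolute constant.
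\end{lem}

Given deterministic linear maps $B,\Psi_1,\Psi_2,\Psi_3$ on $\M$, consider the family
\begin{equation}\label{eq:L}
L(U)=B+\sum_{i=1}^3\Ad_{U_i}\Psi_i .
\end{equation}
For each matrix unit $e\in\M$ let $v^e=\adj(L)e$, where $\adj$ is the adjugate. Define $J^e:\M^3\to\M$ by $J^e\xi=\sum_i[\xi_i,\Ad_{U_i}\Psi_iv^e]$. We say that $U$ is \emph{$\ell$-regular} if $L(U)$ is invertible and all the polynomials $L$, $v^e$, $J^e$ and $\ad_{\Psi_iv^e}$ are $\ell$-tame at $U$. Here $v^e$ is viewed as a column of length $n^2$. A nonzero polynomial vanishes only on a null set, so if $\det L$ is not identically zero, then Lemma \ref{lem:tame} gives
\begin{equation}\label{eq:reg}
\P(U\text{ is not $\ell$-regular})\le Cn^{13}\ell^{-1/2}.
\end{equation}
The \emph{leading vector} of $L=L(U)$ is $v=L^{-1}e/\|L^{-1}e\|_2$, for a matrix unit $e$ maximizing $\|L^{-1}e\|_2$. It satisfies
\begin{equation}\label{eq:lead}
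\|Lv\|_2\le n\,s_{\min}(L).
\end{equation}
The core of the paper is the following deterministic statement.

\begin{prop}\label{prop:key}
For every $c\in(0,1)$ there are $b\ge2$ and $n_0$ with the following property. Let $\ell\ge n\ge n_0$ and $r=\lceil cn\rceil$. Suppose that $\|B\|,\|\Psi_i\|,\|\Psi_i^{-1}\|\le\ell$ and that $U$ is $\ell$-regular. Let $v$ be the leading vector of $L=L(U)$ and let $w\in\M$ with $\|w\|_2=1$. Then
\[
\sigma_r(\Psi_1v)\ge\ell^{-1}\ \text{ and }\ \sigma_r(w)\ge\ell^{-1}
\qquad\Longrightarrow\qquad\|L^\tp w\|_2\ge\ell^{-b}.
\]
\end{prop}

The idea is that $\Psi_iv$ can move in essentially no more directions than the dimension of its conjugacy class. Hence any one of the three unitaries can undo the effect of another on $v$. We move $U_1$ twice, compensating once with $U_2$ and once with $U_3$. If $w$ is a left null vector, the mixed second derivative forces a product of two commutator maps to vanish, and then $w$ or $\Psi_1v$ must be nearly scalar. This reasoning is in the spirit of Terracini's lemma on secant varieties.

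Lemma \ref{lem:tame} is proved in Section \ref{sec:tame} and Proposition \ref{prop:key} in Section \ref{sec:key}. The latter uses two lemmas of linear algebra, proved in Section \ref{sec:alg}. Section \ref{sec:smin} excludes nearly scalar null vectors and proves Theorem \ref{thm:smin}. Section \ref{sec:esd} completes Girko's method, and Section \ref{sec:RV} proves Proposition \ref{prop:RV}. The constant $C$ may change from line to line and never depends on $n$.

\section{Proof of Lemma \ref{lem:tame}}\label{sec:tame}

We begin with an elementary form of the lemma on the logarithmic derivative. Let $f$ be a nonzero trigonometric polynomial of degree at most $m$, and let $t$ be uniform on $[0,2\pi]$. Write $f(t)=\gamma e^{-\ii mt}\prod_j(e^{\ii t}-\zeta_j)$, with at most $2m$ factors. Then $|f'/f|\le m+\sum_j|e^{\ii t}-\zeta_j|^{-1}$. Since $\sup_\zeta\E|e^{\ii t}-\zeta|^{-1/2}$ is finite, $\E|f'/f|^{1/2}\le Cm$.

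If $f$ takes values in a Euclidean space, apply this to $g^*f$ for a standard complex Gaussian vector $g$. For each $t$, with probability at least $1/2$ we have both $|g^*f'(t)|\ge\frac12\|f'(t)\|_2$ and $|g^*f(t)|\le2\|f(t)\|_2$. Hence $\E(\|f'\|_2/\|f\|_2)^{1/2}\le Cm$, whatever the dimension, and
\begin{equation}\label{eq:logder}
\P\big(\|f'(t)\|_2>M\|f(t)\|_2\big)\le CmM^{-1/2}.
\end{equation}
This bound also holds when $f$ is identically zero.

After padding with zeros, we may assume that $X$ is a $p\times p$ matrix. The orthogonal projections $\pi$ onto the vectors $e_j$, $e_j+e_k$ and $e_j+\ii e_k$, $j<k$, form a basis of $\M$. Placing $\ii\pi$ in one of three components gives a basis of $\M^3$. The coefficients of any $\xi$ in this basis have absolute sum at most $Cn\|\xi\|_2$. Let $f_k$ be the vector of all $k\times k$ minors of $X$, with $f_0=1$. As $e^{\ii t\pi}=I+(e^{\ii t}-1)\pi$, along each basis direction $f_k$ is a trigonometric polynomial of degree at most $pq$. By \eqref{eq:logder} and invariance of the Haar measure, outside an event of probability $Cn^2p^2qM^{-1/2}$,
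\begin{equation}\label{eq:minors}
\|f_k'\|_2\le M\|f_k\|_2\quad\text{at $U$, for all $k$ and all basis directions.}
\end{equation}

Fix such a $U$ and one direction. Multiplying $X$ on both sides by constant unitary matrices preserves \eqref{eq:minors}, so assume that $X(U)=\diag(s_1,\dots,s_p)$. For $\eta>0$ let
\[
y_l=\frac{(\eta e_l,\,Xe_l)}{\sqrt{\eta^2+s_l^2}}\in\C^{2p},\qquad f=y_1\wedge\dots\wedge y_p,
\]
where the numbers $s_l$ are kept constant. Up to signs and a common constant factor, the coordinates of $f$ are those of $\eta^{p-k}f_k$, $0\le k\le p$. At $U$ the $y_l$ are orthonormal, so \eqref{eq:minors} gives $\|f'\|_2\le M$. The unit vector $y_j^\perp=(-s_je_j,\eta e_j)/\sqrt{\eta^2+s_j^2}$ is orthogonal to all the $y_l$. Take the inner product of $f'$ with the wedge obtained from $f$ by replacing $y_l$ with $y_j^\perp$. This gives
\[
\eta\,|X'_{jl}|\le M\sqrt{(\eta^2+s_j^2)(\eta^2+s_l^2)} .
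\]
Optimizing over $\eta$, we get $|X'_{jl}|\le M(s_j+s_l)$. Thus $X'=AX+XA$ for a matrix $A$ whose entries are bounded by $M$. Extending linearly from the basis directions yields \eqref{eq:tame} with $\ell=CnpM$, which proves the lemma. \qed

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

We first record what regularity gives at a fixed $n$. Multiply $v^e$ and $J^e$ by the constant that makes $v^e(U)$ equal to the leading vector. This does not affect tameness. Denote the resulting polynomials by $v$ and $J$, and set
\[
v_i=\Ad_{U_i}\Psi_iv,\qquad \cD\xi=D_\xi v=\cD_1\xi_1+\cD_2\xi_2+\cD_3\xi_3 .
\]
Thus $J\xi=\sum_i[\xi_i,v_i]=(D_\xi L)v$. Tameness of $v$ gives $\|\cD\|\le2\ell$. The function $Lv$ is always a multiple of $e$, so differentiating it gives
\begin{equation}\label{eq:JD}
\rank(J+L\cD)\le1 .
\end{equation}
Tameness of $L$ gives $\langle w,J\xi\rangle=\langle w,A_\xi Lv\rangle+\langle L^\tp w,A'_\xi v\rangle$. For $\|w\|_2=1$ it follows that
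\begin{equation}\label{eq:first}
\|J^\tp w\|_2\le\ell\,(\|Lv\|_2+\|L^\tp w\|_2).
\end{equation}
For $x=\Psi_iv$ and $g,h\in\M$ we have $\langle h,(D_\xi\ad_x)g\rangle=\langle\Psi_i\cD\xi,[g,h]\rangle$. Since $\ad_x$ is tame and $\ad_x^\tp=-\ad_x$,
\begin{equation}\label{eq:comm}
|\langle\Psi_i\cD\xi,[g,h]\rangle|\le\ell\|\xi\|_2\big(\|[x,g]\|_2\|h\|_2+\|g\|_2\|[x,h]\|_2\big).
\end{equation}

Finally, for $y\in\M$ define $H_y=\bigoplus_{i=1}^3\ad_y\ad_{v_i}$ on $\M^3$, and $Y:\M\to\M^3$ by $Y\zeta=([y,\Ad_{U_i}\Psi_i\zeta])_{i\le3}$. From $D_\xi v_i=[\xi_i,v_i]+\Ad_{U_i}\Psi_i\cD\xi$ we get
\[
\langle y,(D_\xi J)\xi'\rangle=\sum_i\langle\xi'_i,[D_\xi v_i,y]\rangle=\langle\xi',H_y\xi-Y\cD\xi\rangle .
\]
By tameness of $J$, the left side equals $\langle A_\xi^\tp y,J\xi'\rangle+\langle J^\tp y,A'_\xi\xi'\rangle$. Setting $X\xi=A_\xi^\tp y$, we obtain
\begin{equation}\label{eq:second}
\|H_y-J^\tp X-Y\cD\|\le\ell\|J^\tp y\|_2,\qquad\|X\|,\|Y\|\le4\ell\|y\|_2 .
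\end{equation}

Suppose now that the proposition fails. Then there is a sequence of counterexamples with $n\to\infty$ and $b\to\infty$. Fix a free ultrafilter on its index set. In this section and the next, all objects are sequences, all limits are taken along the ultrafilter, and a statement holds if it holds on a set in the ultrafilter.

Call a linear map, vector or scalar $X$ \emph{moderate} if $\|X\|\le\ell^C$ for some constant $C$. Call it \emph{negligible} if $\|X\|\le\ell^{-C}$ for every $C$, and write $X\equiv X'$ if $X-X'$ is negligible. Let $\cN_t(X)$ be the number of singular values of $X$ exceeding $t$. For moderate $X$ define
\[
\rk X=\sup_C\,\lim\frac{\cN_{\ell^{-C}}(X)}{n},\qquad
\Rk X=\sup_C\,\lim\frac{\cN_{\ell^{-C}}(X)}{n^2}.
\]
We use $\rk$ on spaces of dimension $O(n)$ and $\Rk$ on spaces of dimension $O(n^2)$. The min-max principle gives
\begin{equation}\label{eq:N}
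\cN_{s+t}(X+Y)\le\cN_s(X)+\cN_t(Y),\qquad\cN_{st}(XY)\ge\cN_s(X)+\cN_t(Y)-k,
\end{equation}
where $k$ is the dimension of the domain of $X$. The following facts are stated for $\Rk$ and hold equally for $\rk$.
\begin{itemize}
\item[(R1)] $\Rk$ is unchanged by transposition and by negligible perturbations. It is additive over direct sums and subadditive over sums, and it does not increase under multiplication by a moderate map. Also $\Rk XY\ge\Rk X+\Rk Y-\lim k/n^2$.
\item[(R2)] There is an orthogonal projection $P$ with $XP\equiv0$ and $\Rk(1-P)=\Rk X$.
\item[(R3)] For each $\vep>0$ there is a moderate $X^+$ such that $XX^+$ is an orthogonal projection, of a rank $m$ with $\lim m/n^2\ge\Rk X-\vep$. There are also moderate $E,F$ with $FXE=I_m$.
\end{itemize}
Here (R1) follows from the definition and \eqref{eq:N}. For (R3), invert $X$ on its singular values above $\ell^{-C}$, with $C$ large. For (R2), let $C_*$ be the largest positive integer $C\le n$ with $n^{-2}\cN_{\ell^{-C}}(X)\le\Rk X+1/C$. Then $C_*\to\infty$, and we take for $P$ the spectral projection of $|X|$ on $[0,\ell^{-C_*}]$.

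We need two lemmas, whose proofs are postponed to Section \ref{sec:alg}. The first is a stable form of the classical fact that every matrix commutes with a matrix having a cyclic vector. Centralizer dimensions for ultraproduct ranks also appear, for another purpose, in \cite{JZ}.

\begin{lem}\label{lem:cyclic}
For every moderate $x\in\M$ and $\vep\in(0,1/4)$ there is a moderate $g\in\M$ with $[x,g]\equiv0$ and $\Rk\ad_g\ge1-2\vep$.
\end{lem}

The second is a quantitative form, for matrices, of Posner's theorem on products of derivations \cite{Po}.

\begin{lem}\label{lem:posner}
Let $x,y\in\M$ satisfy $\|x\|,\|y\|\le1$ and $\sigma_r(x),\sigma_r(y)\ge t>0$. Then $\ad_y\ad_x$ has at least $\frac12\lfloor r/24\rfloor^2$ singular values that are at least $\frac23(t/2n)^3$.
\end{lem}

We claim that
\begin{equation}\label{eq:equal}
\Rk\cD_i=\Rk\cD\qquad\text{for }i=1,2,3 .
\end{equation}
Let $x=\Psi_iv$. Take $g$ from Lemma \ref{lem:cyclic}, and take $P$ from (R2) applied to $\ad_x$. By \eqref{eq:comm}, $(\Psi_i\cD)^\tp\ad_gP\equiv0$. As $\Psi_i^{\pm1}$ are moderate, (R1) gives
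\[
0\ge\Rk\cD+(1-2\vep)+(1-\Rk\ad_x)-2 .
\]
Letting $\vep\to0$, we find that $\Rk\cD\le\Rk\ad_x=\Rk\ad_{v_i}$. On the other hand, restricting \eqref{eq:JD} to the $i$th component gives $\Rk\ad_{v_i}\le\Rk\cD_i\le\Rk\cD$. This proves \eqref{eq:equal}.

Next fix $\vep>0$. Apply (R3) to $\cD_2$, and set $\Pi=\cD_2\cD_2^+$ and $Z_2=\cD_2^+\cD_1$. The map
\[
(\zeta,\zeta')\mapsto\cD(\zeta,\ \cD_2^+\zeta'-Z_2\zeta,\ 0)=(1-\Pi)\cD_1\zeta+\Pi\zeta'
\]
consists of two blocks with orthogonal ranges. Hence $\Rk\big((1-\Pi)\cD_1\big)+\Rk\Pi\le\Rk\cD$. By \eqref{eq:equal}, $\Rk(\cD_1-\cD_2Z_2)\le\vep$. In the same way there is a moderate $Z_3$ with $\Rk(\cD_1-\cD_3Z_3)\le\vep$. Define
\[
\iota_2\zeta=(\zeta,-Z_2\zeta,0),\qquad\iota_3\zeta=(\zeta,0,-Z_3\zeta).
\]
Then $\Rk\cD\iota_2\le\vep$, and \eqref{eq:JD} gives $\Rk J\iota_3\le\vep$.

Along our sequence $L^\tp w\equiv0$. So $Lv\equiv0$ by \eqref{eq:lead}, and $J^\tp w\equiv0$ by \eqref{eq:first}. The map $H_w$ is block diagonal, and $\iota_2,\iota_3$ overlap only in the first component. Therefore \eqref{eq:second} gives
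\[
\ad_w\ad_{v_1}=\iota_3^\tp H_w\iota_2\equiv(J\iota_3)^\tp X\iota_2+\iota_3^\tp Y(\cD\iota_2).
\]
Thus $\Rk(\ad_w\ad_{v_1})\le2\vep$ for every $\vep>0$. But Lemma \ref{lem:posner}, with $x=v_1/\ell$, $y=w$ and $t=\ell^{-2}$, shows that $\Rk(\ad_w\ad_{v_1})\ge\frac12(c/24)^2$. This contradiction proves the proposition. \qed

\section{Proofs of Lemma \ref{lem:cyclic} and Lemma \ref{lem:posner}}\label{sec:alg}

For a moderate square matrix $y$ of size $n'\le n$, put $\nul y=\lim n'/n-\rk y$. Let $N_j$ be the $j\times j$ nilpotent Jordan block, with ones below the diagonal. We first show that a large kernel allows us to split off many Jordan blocks.

\begin{lem}\label{lem:split}
If $\nul y>\vep$, then there are an integer $j\le2/\vep$ and a matrix $S$, with $S$ and $S^{-1}$ moderate, such that $S^{-1}yS\equiv(N_j\otimes I_m)\oplus y'$ for some $m\ge\vep^2n/5$ and some moderate $y'$.
\end{lem}

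\begin{proof}
Let $\rho_j=\rk y^j$ and $\delta_j=\rho_{j-1}-\rho_j\ge0$. Then $\delta_1>\vep$ and $\sum_j\delta_j\le1$. The first index $j_0$ with $\delta_{j_0}\le\vep/2$ satisfies $j_0-1\le2/\vep$. So for some $j<j_0$,
\[
\rho_{j-1}+\rho_{j+1}-2\rho_j=\delta_j-\delta_{j+1}\ge\vep^2/4 .
\]
By (R2), choose orthogonal projections $P,Q$ with $y^jP\equiv0$ and $Qy^j\equiv0$, whose complements satisfy $\rk P^\perp=\rk Q^\perp=\rho_j$. Then
\[
\begin{pmatrix}y^{j-1}&y^j\\y^j&0\end{pmatrix}\equiv
\begin{pmatrix}Qy^{j-1}P&0\\0&0\end{pmatrix}+
\begin{pmatrix}Q^\perp y^{j-1}&Q^\perp y^j\\0&0\end{pmatrix}+
\begin{pmatrix}Qy^{j-1}P^\perp&0\\y^jP^\perp&0\end{pmatrix}.
\]
One block row operation and one block column operation, each with multiplier $-y$, reduce the left side to $y^{j-1}\oplus(-y^{j+1})$. Each of the last two matrices has $\rk$ at most $\rho_j$. Hence $\rk(Qy^{j-1}P)\ge\vep^2/4$. By (R3) there are moderate $E,F$ and $m\ge\vep^2n/5$ with
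\[
y^jE\equiv0,\qquad Fy^j\equiv0,\qquad Fy^{j-1}E=I_m .
\]

Let $\mathbf E=[E,yE,\dots,y^{j-1}E]$, let $\mathbf F$ have block rows $Fy^{j-1},\dots,Fy,F$, and let $\mathbf N=N_j\otimes I_m$. Then $y\mathbf E\equiv\mathbf{EN}$ and $\mathbf Fy\equiv\mathbf{NF}$. Up to a negligible error, $\mathbf{FE}$ is block triangular with $j$ identity blocks on its diagonal. As $j$ is constant, it has a moderate inverse. Let $E'$ be an isometry onto $\ker\mathbf F$ and set $S=[\mathbf E,E']$. The block rows of $S^{-1}$ are $(\mathbf{FE})^{-1}\mathbf F$ and $E'^*(1-\mathbf E(\mathbf{FE})^{-1}\mathbf F)$, so $S^{-1}$ is moderate. The relations $y\mathbf E\equiv\mathbf{EN}$ and $\mathbf FyE'\equiv0$ give the asserted form of $S^{-1}yS$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cyclic}]
Start from $x'=x$. As long as some moderate scalar $\lambda$ has $\nul(x'-\lambda)>\vep$, apply Lemma \ref{lem:split} to $x'-\lambda$ and replace $x'$ by the remaining summand $y'+\lambda$. This stops after at most $5/\vep^2$ steps. We obtain $S$, with $S^{\pm1}$ moderate, such that
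\[
S^{-1}xS\equiv\bigoplus_k\big((\lambda_k+N_{j_k})\otimes I_{m_k}\big)\oplus x',
\]
where $\nul(x'-\lambda)\le\vep$ for all moderate $\lambda$. Define $g$ by
\[
S^{-1}gS=\bigoplus_k\big(I_{j_k}\otimes\diag(1,2,\dots,m_k)\big)\oplus x' .
\]
Then $g$ is moderate and $[x,g]\equiv0$. At most $\sum_kj_k=O(1)$ of the displayed integer entries lie within $1/3$ of any given $\lambda$. So $\nul(g-\lambda)\le\vep$ for all moderate $\lambda$.

Apply this to the eigenvalue $\lambda$ of $g$ that minimizes $s_{n-\lfloor2\vep n\rfloor}(g-\lambda)$. We get a single constant $C$ such that, for every eigenvalue $\lambda$ of $g$, at most $2\vep n$ singular values of $g-\lambda$ are below $\ell^{-C}$. Choose an orthonormal basis in which $g$ is upper triangular, and split $\xi\in\M$ into columns. The map $\xi\mapsto g\xi-\xi g$ is then block triangular, with diagonal blocks $g-g_{ll}$, $l\le n$. Raise the small singular values of each diagonal block to $\ell^{-C}$. This produces a map $Z$ with
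\[
\rank(Z-\ad_g)\le2\vep n^2,\qquad|\det Z|\ge\ell^{-Cn^2},\qquad\|Z\|\le\ell^{C'}
\]
for some constant $C'$. The last two bounds show that, for any $C''>0$, at most a fraction $(C+C')/C''$ of the singular values of $Z$ are at most $\ell^{-C''}$. Thus $\Rk Z=1$, and $\Rk\ad_g\ge1-2\vep$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:posner}]
Put $m=\lfloor r/24\rfloor$ and $\theta=t/2n$. We construct orthonormal vectors $e_1,f_1,\dots,e_{2m},f_{2m}$ such that $f_j^*xe_l=f_j^*ye_l=0$ for $j\ne l$, and such that $x_j=f_j^*xe_j$ and $y_j=f_j^*ye_j$ satisfy
\[
|x_j|\ge\theta\quad(j\le m),\qquad|y_j|\ge\theta\quad(j>m).
\]
The pair $e_j,f_j$ is chosen in the subspace $W$ orthogonal to $e_l,f_l,xe_l,ye_l,x^*f_l,y^*f_l$ for all $l<j$. Its codimension is less than $12m$. Compressing to $W$ therefore changes a matrix by rank less than $r$, so the compression $x_W$ has $\|x_W-\lambda\|\ge t$ for every $\lambda$.

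Suppose that $|f^*xe|<\theta$ for all orthonormal pairs $e,f$ in $W$. Applying this to the pair $(e\pm f)/\sqrt2$, in both orders, gives $|e^*xe-f^*xf|<2\theta$. In an orthonormal basis of $W$, with $\lambda$ the first diagonal entry, all entries of $x_W-\lambda$ are then smaller than $2\theta$. This contradicts $\|x_W-\lambda\|\ge t$. So a suitable pair exists for $x$, and likewise for $y$.

Now $\ad_y\ad_x\xi=yx\xi-y\xi x-x\xi y+\xi xy$. Compress this map from the orthonormal family $\{e_jf_l^*\}$ to the orthonormal family $\{f_je_l^*\}$. The first and last terms vanish. The result is diagonal, with entries $-\beta_{jl}$, where $\beta_{jl}=x_jy_l+y_jx_l$. For $j,k\le m<l$, the identity
\[
x_j\beta_{kl}+x_k\beta_{jl}-x_l\beta_{jk}=2x_jx_ky_l
\]
shows that one of $\beta_{kl},\beta_{jl},\beta_{jk}$ has modulus at least $\frac23\theta^3$. There are $m^3$ such triples, and each ordered pair occurs in at most $2m$ of them. So at least $m^2/2$ diagonal entries are that large.
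\end{proof}

\section{Proof of Theorem \ref{thm:smin}}\label{sec:smin}

We first exclude approximate null vectors of low rank. The tool is a stable version of lossless dimension expansion (see \cite{GRX} for the algebraic notion).

\begin{lem}\label{lem:low}
Fix $z\ne0$ and let $c=1/(100(d+1))$. There are $C,c'>0$ such that, for large $n$, the following holds with probability at least $1-e^{-c'n}$. For both $\Lambda=\cT_n-z$ and $\Lambda=\cT_n^\tp-z$,
\[
\|x\|\le n^C\big(\|\Lambda x\|+s_{\lceil cn\rceil}(x)\big)\qquad\text{for all }x\in\M .
\]
\end{lem}

\begin{proof}
The map $\cT_n^\tp$ has the form \eqref{eq:T} with $K_i^*,G^*$ in place of $K_i,G$. Let $\tilde K_i,\tilde G$ denote the matrices belonging to $\Lambda$. Outside an event of exponentially small probability, $\|K_i\|\le3$ and $\|G\|\le C$. We claim that for some constant $\delta>0$, again outside such an event,
\begin{equation}\label{eq:expand}
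\cN_\delta(X_E)\ge(d-\tfrac14)r,\qquad X_E=[\tilde K_1E,\dots,\tilde K_dE,E],
\end{equation}
for all $1\le r\le cn$ and all isometries $E:\C^r\to\C^n$.

Fix $E$. The matrix $[\tilde K_1E,\dots,\tilde K_dE]$ has the law of $\Gamma W^{-1/2}$, where $\Gamma=[\Gamma_1,\dots,\Gamma_d]$ is an $n\times dr$ complex Gaussian matrix with entries of variance $1/n$, and $W$ is as follows.
\begin{itemize}
\item In case (L), $W=I$.
\item In case (U), $W=\bigoplus_i\Gamma_i^*\Gamma_i$.
\item In case (V) with $\tilde K_i=K_i$, $W=I_d\otimes\sum_i\Gamma_i^*\Gamma_i$.
\item In case (V) with $\tilde K_i=K_i^*$, the matrix is an $n\times dr$ corner of a Haar unitary of size $dn$. So $W=\hat\Gamma^*\hat\Gamma$, for a $dn\times dr$ Gaussian matrix $\hat\Gamma$ whose first $n$ rows form $\Gamma$.
\end{itemize}
In the last three cases the arithmetic-geometric mean inequality gives $\det W\le(Z/r)^{dr}$, where $nZ$ is a Gamma variable of shape at most $d^2rn$. Hence $\E(\det W)^{18n}\le C^{rn}$. Next, $\det\big(n\Gamma^*(1-EE^*)\Gamma\big)$ is a product of $dr$ independent Gamma variables with shapes in $[0.99n,n]$. Therefore $\E\det\big(\Gamma^*(1-EE^*)\Gamma\big)^{-0.95n}\le C^{rn}$. Since
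\[
\det(X_E^*X_E)=\det\big(\Gamma^*(1-EE^*)\Gamma\big)/\det W,
\]
H\"older's inequality with exponents $19/18$ and $19$ gives $\E\det(X_E^*X_E)^{-0.9n}\le C^{rn}$.

If $\|K_i\|\le3$ and more than $5r/4$ of the $(d+1)r$ singular values of $X_E$ are at most $2\delta<1$, then $\det(X_E^*X_E)\le C^r\delta^{5r/2}$. By Markov's inequality this has probability at most $(C\delta^{9/4})^{rn}$. On the same norm event $X_E$ is $C$-Lipschitz in $E$ for the operator norm. The isometries have a $\delta/C$-net of size at most $(3C/\delta)^{2rn}$. Thus \eqref{eq:expand} fails on the norm event with probability at most $\sum_{r\ge1}(C\delta^{1/4})^{rn}$. Here $C$ does not depend on $\delta$, so a small $\delta$ proves the claim.

Write $\Lambda x=\sum_{i=1}^pa_ixb_i^*$. In cases (U) and (V) take $p=d+1$, $(a_i)=(\tilde K,-zI)$ and $(b_i)=(\tilde K,I)$. In case (L) take $p=d+2$, $(a_i)=(\tilde K,I,\tilde G-zI)$ and $(b_i)=(\tilde K,\tilde G,I)$. In every case $2d-p\ge1$.

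Given $x$ and $r\le cn$, put $k=\lceil r/2p\rceil-1$. Split the singular value decomposition as $x=x_1+x_2+x_3$, where $x_1=E\Sigma F^*$ carries the largest $r$ singular values and $x_2$ the next $k$. Then
\[
\Lambda x_1=[a_1E,\dots,a_pE]\,(I_p\otimes\Sigma)\,[b_1F,\dots,b_pF]^* .
\]
By \eqref{eq:expand} and \eqref{eq:N}, at least $2(d-\frac14)r-pr\ge r/2$ singular values of $\Lambda x_1$ are at least $s_r(x)/C$. On the other hand, $\rank\Lambda x_2\le pk<r/2$ and $\|\Lambda x_3\|\le Cs_{r+k+1}(x)$. It follows that
\[
s_r(x)\le C\|\Lambda x_1+\Lambda x_2\|\le C\big(\|\Lambda x\|+s_{\lceil r+r/2p\rceil}(x)\big).
\]
Starting from $r=1$, the index exceeds $cn$ after $O(\log n)$ iterations. Each costs a constant factor, which proves the lemma.
\end{proof}

We now prove Theorem \ref{thm:smin}. A Ginibre matrix satisfies $\P(s_{\min}\le t)\le n^2t^2$. In case (V) we can write $K_i=\Gamma_i(\sum_l\Gamma_l^*\Gamma_l)^{-1/2}$ with independent $n\times n$ Ginibre matrices $\Gamma_i$. So in all cases, with probability $1-o(n^{-a})$,
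\begin{equation}\label{eq:cond}
\|K_i\|\le3,\qquad\|K_i^{-1}\|\le n^{a+2},\qquad\|G\|\le C .
\end{equation}
Let $U=(U_1,U_2,U_3)$ be Haar distributed and independent of these matrices. We build a copy $\cT'$ of $\cT_n$ as follows.

If $d\ge3$, replace $K_i$ by $U_iK_i$ for $i\le3$. This leaves $G$ unchanged. Then $L_0=\cT'-z$ has the form \eqref{eq:L}, with $\Psi_ix=K_ixK_i^*$.

If $d=2$, replace $K_i$ by $U_3^*U_iK_i$ for $i=1,2$. Then $L_0=\Ad_{U_3}(\cT'-z)$ has the form \eqref{eq:L}, with $B=0$, with $\Psi_1,\Psi_2$ as before, and with $\Psi_3=-z$.

In both cases $\cT'$ has the law of $\cT_n$, and $s_{\min}(L_0)=s_{\min}(\cT'-z)$. Condition on $K_i,G$ satisfying \eqref{eq:cond}. Choose $\vep\in[0,e^{-n}]$ so that the determinant of $L=L_0+\vep$ is not identically zero. Let $\ell=n^{a_1}$, where the constant $a_1$ is large. By \eqref{eq:reg} and Lemma \ref{lem:low}, with total probability $1-o(n^{-a})$ the bounds \eqref{eq:cond} hold, $U$ is $\ell$-regular, and $\cT'$ satisfies the conclusion of Lemma \ref{lem:low}.

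Let $r=\lceil cn\rceil$ and let $b$ be given by Proposition \ref{prop:key}. Suppose that $s_{\min}(L_0)\le\frac12\ell^{-b}$ on this event. Then some unit $w$ has $\|L^\tp w\|_2<\ell^{-b}$, and the leading vector has $\|Lv\|_2\le1/\ell$. By the proposition, either $\sigma_r(K_1vK_1^*)<1/\ell$ or $\sigma_r(w)<1/\ell$.

In the first case put $\Lambda=\cT'-z$, $u=v$ and $m=(K_1^*K_1)^{-1}$. In the second put $\Lambda=(\cT')^\tp-z$, $m=I$, and $u=w$ if $d\ge3$ or $u=U_3^*wU_3$ if $d=2$. Either way $\|u\|_2=1$, $\frac19I\le m\le n^{2a+4}I$, and for some $\lambda\in\C$ the matrix $x=u-\lambda m$ satisfies
\[
\|\Lambda u\|\le2/\ell,\qquad s_r(x)\le n^{2a+4}/\ell .
\]
The matrix $\Lambda m+zm$ is Hermitian, so $s_n(\Lambda m)\ge|\Im z|/9$. Also $s_n(\Lambda x)\le Cs_r(x)$, because $\Lambda$ multiplies ranks by at most $p$ and $p(r-1)<n$. From $\lambda\Lambda m=\Lambda u-\Lambda x$ we get
\[
|\lambda|\le C\big(\|\Lambda u\|+s_r(x)\big).
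\]
Hence $\|\lambda m\|$ and $\|\Lambda x\|$ are at most $n^C/\ell$, and Lemma \ref{lem:low} gives the same type of bound for $\|x\|$. Thus $1=\|u\|_2\le n^C/\ell$, where $C$ does not depend on $a_1$. This is false once $a_1>C$. So $s_{\min}(\cT'-z)>\frac12n^{-a_1b}$ with probability $1-o(n^{-a})$. \qed

\section{Proofs of Theorem \ref{thm:KM} and Theorem \ref{thm:brown}}\label{sec:esd}

The next lemma is Step 1 of Girko's method. The interpolation in $1/n$ used in its proof is that of \cite{CGTV,CGV}. Put $\phi_\eta(s)=\frac12\log(s^2+\eta^2)$, $\eta_0=n^{-1/200}$ and $\eta_1=n^{-1/100}$.

\begin{lem}\label{lem:meso}
For each $z\in\C$ and $\eta\in\{\eta_0,\eta_1\}$, almost surely $\int\phi_\eta\,d\nu_n^z-\int\phi_\eta\,d\nu^z\to0$.
\end{lem}

\begin{proof}
Let $\Lambda=\cT_n-z$. Choose $R\ge\|\mathfrak t-z\|^2$ and $c>0$ such that $\P(\|\Lambda\|>t)\le e^{-cnt}$ for $t\ge\sqrt R$. This is possible by boundedness in cases (U) and (V), and by Gaussian concentration in case (L). Let $h$ be a real polynomial of degree at most $q$ with $|h|\le1$ on $[0,R]$. Comparison with the Chebyshev polynomial gives $|h(x)|\le(4x/R)^q$ for $x\ge R$. So for $n\ge Cq$,
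\begin{equation}\label{eq:tail}
\E\big[\|h(\Lambda^*\Lambda)\|;\ \|\Lambda\|^2>R\big]\le2e^{-c'n}.
\end{equation}
In particular, $\psi(n)=\E\,n^{-2}\Tr h(\Lambda^*\Lambda)$ satisfies $|\psi(n)|\le3$ for such $n$.

The matrix of $\cT_n$ is $\sum_iK_i\otimes\overline{K_i}+G\otimes I+I\otimes\overline G$. Hence $\psi(n)$ is a fixed linear combination of terms $n^{-2}\E[\Tr w_1\Tr w_2]$, where $w_1,w_2$ are words in $K_i,K_i^*,H$ of total length at most $8q$. Convergence of $\star$-moments and the tail bound give $\psi(n)\to\psi(\infty)=\int h(s^2)\,d\nu^z$.

In case (L), Wick's formula shows that $\psi(n)$ is a Laurent polynomial in $1/n$ of degree $O(q)$. In cases (U) and (V), put $N=n$ and $N=dn$, respectively. For $n\ge8q$, the Weingarten formula \cite{CS} writes $\psi(n)$ as a fixed linear combination of powers $n^j$, $|j|=O(q)$, times products of the functions
\[
\mathrm{Wg}(N,\pi)=\frac1{k!}\sum_{\lambda\vdash k}\frac{\chi^\lambda(1)\chi^\lambda(\pi)}{\prod_{(i,j)\in\lambda}(N+j-i)},\qquad\pi\in S_k ,
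\]
whose orders $k$ add up to at most $8q$. Define $g(1/n)=\prod_{j=1}^{8q}(1-j^2/N^2)^{8q}$ in these two cases, and $g=1$ in case (L). Then $g(1/n)\psi(n)=f(1/n)$ for a Laurent polynomial $f$ of degree at most $D=Cq^2$. As $\psi$ converges, $f$ is a polynomial with $f(0)=\psi(\infty)$.

Let $n_1=4D^2$ and let $\|f\|$ be the supremum of $|f|$ on $[0,1/n_1]$. Markov's polynomial inequality bounds $|f'|$ there by $2D^2n_1\|f\|$. Each point of the interval is within $n_1^{-2}$ of some $1/n$ with $n\ge n_1$, where $|f|\le3$. So $\|f\|\le3+\frac12\|f\|$, that is, $\|f\|\le6$. Since $|1-g(1/n)|\le Cq^4/n^2$, we conclude that
\begin{equation}\label{eq:poly}
|\psi(n)-\psi(\infty)|\le Cq^8/n\qquad(n\ge n_1).
\end{equation}

Take $q=\lceil n^{3/100}\rceil$. On $[0,R]$ the function $x\mapsto\frac12\log(x+\eta^2)$ is $\eta^{-2}$-Lipschitz and bounded by $C\log n$. By Jackson's theorem it is within $Cn^{-1/100}$ of a polynomial of degree $q$. Now \eqref{eq:tail} and \eqref{eq:poly} give $\E\int\phi_\eta\,d\nu_n^z-\int\phi_\eta\,d\nu^z\to0$.

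It remains to remove the expectation. On the set $\{\|K_i\|,\|H\|\le3\}$, the Hoffman--Wielandt inequality shows that $\int\phi_\eta\,d\nu_n^z$ is $C\eta^{-1}n^{-1/2}$-Lipschitz in these matrices, for the Hilbert--Schmidt norm. In case (L), extend it from this set with the same Lipschitz constant. The complement has exponentially small probability, so the mean changes by $o(1)$. Gaussian concentration, or concentration on products of unitary groups \cite[Theorem 5.17]{Me}, bounds the probability of a deviation $t$ from the mean by $2\exp(-n^2\eta^2t^2/C)$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:brown}]
Fix $z\notin\R$ with $F(z)>-\infty$. Almost every $z$ is of this kind. By monotone convergence and Lemma \ref{lem:meso}, both $\int\phi_{\eta_0}\,d\nu_n^z$ and $\int\phi_{\eta_1}\,d\nu_n^z$ tend to $F(z)$ almost surely. By Theorem \ref{thm:smin} with $a=2$, almost surely $\nu_n^z$ is supported in $[n^{-b},\infty)$ for all large $n$. On that interval, for large $n$,
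\begin{equation}\label{eq:pointwise}
0\le\phi_{\eta_1}(s)-\log s\le C\big(\phi_{\eta_0}(s)-\phi_{\eta_1}(s)\big).
\end{equation}
Indeed, for $s\le\eta_1$ the middle term is at most $(b+1)\log n$, while $\phi_{\eta_0}-\phi_{\eta_1}\ge\frac12\log(\eta_0^2/2\eta_1^2)$. For $s\ge\eta_1$ we have $(\eta_0^2-\eta_1^2)/(s^2+\eta_1^2)\ge\eta_1^2/s^2$, so the inequality holds with $C=1$.

Integrating \eqref{eq:pointwise} shows that $F_n(z)=n^{-2}\log|\det(\cT_n-z)|$ tends to $F(z)$ almost surely. By Fubini's theorem, almost surely $F_n\to F$ almost everywhere. Almost surely the eigenvalues stay in a bounded set, so the logarithmic potentials $F_n$ are bounded in $L^2_{\mathrm{loc}}(\C)$. Hence $F_n\to F$ in $L^1_{\mathrm{loc}}(\C)$. The ESD of $\cT_n$ is $\frac1{2\pi}\Delta F_n$, and it therefore converges weakly to $\frac1{2\pi}\Delta F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KM}]
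In case (U), a nontrivial reduced word $w$ in the unitaries $k_i\otimes\overline{k_i}$ has trace $|\tau(w(k))|^2=0$. So these are free Haar unitaries, and the Brown measure of their sum $\mathfrak t$ is $\mu_d$ by \cite[Example 5.5]{HL}. The first assertion now follows from Theorem \ref{thm:brown}.

Let $\cT_n^0$ be the restriction of $\cT_n$ to traceless matrices. Bordenave and Collins \cite{BCo} proved that, on this subspace, the norm of every fixed polynomial in the $\Ad_{U_i}$ converges to the norm of the same polynomial in free Haar unitaries. Thus $\|(\cT_n^0)^k\|\to\|\mathfrak t^k\|$ in probability for each $k$. Haagerup's inequality \cite{Haa} gives $\|\mathfrak t^k\|\le(k+1)d^{k/2}$. Hence the spectral radius of $\cT_n^0$ is at most $\sqrt d+o(1)$ in probability. As the support of $\mu_d$ is the whole disc, Hausdorff convergence follows.
\end{proof}

\section{Proof of Proposition \ref{prop:RV}}\label{sec:RV}

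A general $B$ need not preserve low rank, so Lemma \ref{lem:low} is not available. We use \eqref{eq:second} a second time in its place.

Let $\Psi_i=t_i$ in \eqref{eq:L}, and extend $B$ to $\M$ so that $L(I)=I$. Add to $B$ a scalar in $[0,e^{-n}]$, so that $\det L$ is not identically zero. This does not affect the assertion. The transpose $L^\tp$ is a family of the same form in the variables $U_i^*$. By \eqref{eq:reg}, with probability at least $1-n^{-a}$ we are at an $n^C$-regular point of both families. Let $v$ and $w$ be their leading vectors. We may assume that $s_{\min}(L)\le1/(4n)$. By \eqref{eq:lead}, the scalar part of $v$ then has Hilbert--Schmidt norm at most $1/4$. So $\sigma_1(v)\ge1/(2\sqrt n)$. We claim that
\begin{equation}\label{eq:step}
\sigma_{\lceil3r/4\rceil}(v)\le n^C\sigma_{r+1}(v)\qquad\text{for }1\le r\le n/100 .
\end{equation}

Let $\lambda$ attain $\theta=\sigma_{r+1}(v)$, and let $x$ be the truncation of $v-\lambda I$ to its largest $r$ singular values. Fix a unit vector $f_0\in\ker x\cap\ker x^*$. For unit vectors $f\in\ker x$ and $f'\in\ker x^*$, the matrices $g=ff_0^*$ and $h=f_0f'^*$ commute with $x$, and $[g,h]=ff'^*-(f'^*f)f_0f_0^*$. With $\zeta=\cD\xi$, \eqref{eq:comm} gives
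\[
\big|f'^*\big(\zeta-(f_0^*\zeta f_0)I\big)f\big|\le n^C\theta\|\xi\|_2 .
\]
Let $P,P'$ project onto $\ker x$ and $\ker x^*$. The map $\zeta\mapsto\zeta-P'\big(\zeta-(f_0^*\zeta f_0)I\big)P$ has rank at most $2rn+1$. So $\cD$ is within $n^C\theta$ of a map of at most that rank. By \eqref{eq:JD}, $J$ is within $n^C\theta$ of a map of rank at most $2rn+2$.

Put $x_i=t_iU_ixU_i^*$. Let $y$ be the orthogonal projection onto the common kernel of all the $x_i$ and $x_i^*$, so that $\rank y\ge n-6r$. Then $J^\tp y=([v_i,y])_{i\le3}$ has norm at most $n^C\theta$. By \eqref{eq:second}, the map $\bigoplus_i\ad_y\ad_{x_i}$ is within $n^C\theta$ of a map of rank at most $4rn+3$.

On the other hand, $\ad_y\ad_{x_i}\xi=-y\xi x_i-x_i\xi y$. The two terms act on the orthogonal blocks $y\M(1-y)$ and $(1-y)\M y$. Each has every nonzero singular value of $x_i$ with multiplicity $\rank y$. So at least
\[
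6\lceil3r/4\rceil(n-6r)\ge4.23\,rn>4rn+3
\]
singular values of the direct sum are at least $n^{-a}s_{\lceil3r/4\rceil}(x)$. Since $s_j(x)\ge\sigma_j(v)$ for $j\le r$, this proves \eqref{eq:step}.

As $\lceil3r/4\rceil\le\frac34(r+1)$, applying \eqref{eq:step} $O(\log n)$ times gives $\sigma_{\lceil n/100\rceil}(v)\ge e^{-C\log^2n}$. The same bound holds for $w$. Now apply Proposition \ref{prop:key} with $c=1/100$ and $\ell=e^{C'\log^2n}$, for a large constant $C'$. Together with \eqref{eq:lead} for $L^\tp$, it gives
\[
n\,s_{\min}(L)\ge\|L^\tp w\|_2\ge e^{-bC'\log^2n},
\]
which completes the proof. \qed

\end{document}
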